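\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{remark}[thm]{REMARK}
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{cor}[thm]{COROLLARY}
\numberwithin{equation}{section}


\begin{document}
\title[Small-time global control of the heat flow]{Small-time global controllability of the harmonic map heat flow in any dimension}
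\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the harmonic map heat flow from a compact Riemannian manifold of any dimension to a sphere, driven by a force supported in an arbitrarily small open set. We prove that homotopy is the only obstruction to controllability. In any given time, every state can be steered exactly onto every smooth trajectory of its homotopy class, by a smooth control and along a smooth solution. In particular, a localized force can always prevent blow-up. The domain may be closed or carry Dirichlet or Neumann conditions, and the sphere may be replaced by any compact locally symmetric space of nonnegative curvature. The proof sends a high-frequency thermal wave along a geodesic of the target. A Carleman estimate shows that the instability of this wave acts as a control at a distance.
\end{abstract}
\subjclass[2020]{35K58, 58E20, 93B05, 93C20}
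\thanks{\textit{Keywords.} harmonic map heat flow, small-time global controllability, blow-up, Carleman estimate, return method.}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $(M,g_M)$ be a smooth compact connected Riemannian manifold of dimension $n\geq1$, possibly with boundary, and let $\cN$ be a closed connected Riemannian submanifold of $\R^m$. The tension field $\tau(u)$ of a map $u:M\to\cN$ is the projection of $\Delta u$ onto $T_u\cN$. For the sphere $\Sph^k$ it equals $\Delta u+|\nabla u|^2u$. Harmonic maps are the zeros of $\tau$, and the heat flow $\partial_tu=\tau(u)$ was introduced by Eells and Sampson \cite{ES} in order to find them. When $M$ is a domain of $\R^3$ and $\cN=\Sph^2$, this flow is the basic model for the relaxation of a nematic liquid crystal.

In dimension one all solutions are global. In higher dimensions, smooth sphere-valued solutions may blow up in finite time. This was shown by Coron and Ghidaglia \cite{CG} for $n\geq3$, and by Chang, Ding and Ye \cite{CDY} for $n=2$. Moreover, a homotopy class need not contain a harmonic map \cite{EW}.

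Fix a nonempty open subset $\omega$ of the interior $M^\circ$ of $M$. We study the controlled equation
\begin{equation}\label{eq:control}
\partial_tu-\tau(u)=\mathbf 1_\omega f^{u^\perp},\qquad u(0,\cdot)=u_0,
\end{equation}
where $f$ is $\R^m$-valued and $f^{u^\perp}$ is its projection onto $T_u\cN$. If $\partial M\neq\emptyset$, we impose throughout one of the two conditions
\begin{equation}\label{eq:bc}
u=u_b\ \text{ on }\partial M,\qquad\text{or}\qquad\partial_{\mathbf n}u=0\ \text{ on }\partial M,
\end{equation}
where $u_b:\partial M\to\cN$ is a given smooth map. In the Dirichlet case, homotopies are understood relative to $\partial M$.

The global control problem for \eqref{eq:control} was first studied by Coron and Xiang \cite{CX}, for $M=\mathbb T^1$. They proved that, for $\cN=\Sph^k$ with $k\geq2$, every state can be steered to every harmonic map in a sufficiently large time. They also proved that two homotopic harmonic maps can be joined in any time, for any compact target. They asked whether global controllability holds in small time, and what happens when the circle is replaced by a general domain or manifold. For wave maps from the circle, Coron, Krieger and Xiang \cite{CKX} later showed that global controllability is equivalent to homotopy.

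Much less is available for $n\geq2$. Liu \cite{Liu} obtained local controllability with a localized field, and global controllability with a field acting on the whole domain. Jiao and Tai \cite{JT} proved controllability with a localized field for the Landau--Lifshitz--Gilbert equation on $\mathbb T^2$, for data of small energy. Forcing by low Fourier modes is considered in \cite{MFH}. Xiang \cite{X} asked whether a control can create or prevent blow-up. For corotational maps from the disk to $\Sph^2$, he showed that a boundary control prevents it for data lying below explicit profiles.

The argument of \cite{CX} waits for the free flow to approach a harmonic map, and that of \cite{X} uses a scalar comparison principle. Neither tool is available for general data when $n\geq2$. The free solution may become singular far from $\omega$ after a very short time, so any global result has to act on the whole map before this happens.

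\subsection{The main results}
Fix $q>n+2$. The state space $\mathbf H$ is the set of maps in $W^{2-2/q,q}(M;\cN)\subset C^1(M;\cN)$ that satisfy \eqref{eq:bc}. We write $\|\cdot\|_{\mathbf H}$ for the $W^{2-2/q,q}$ norm. In the whole paper we assume that
\begin{equation}\label{eq:target}
\cN\text{ is locally symmetric and has nonnegative sectional curvature.}
\end{equation}
This covers spheres, projective spaces, Grassmannians, compact Lie groups with bi-invariant metrics, and their Riemannian quotients.

\subsubsection{\textbf{Small-time global exact controllability}}

\begin{thm}[Controllability is equivalent to homotopy]\label{thm:exact}
Let $T>0$ and $u_0\in\mathbf H$. Let $\bar u$ be a smooth solution of $\partial_t\bar u=\tau(\bar u)$ and \eqref{eq:bc} on $[T',T]\times M$, for some $T'<T$. The following are equivalent.
\begin{itemize}
\item[(a)] The maps $u_0$ and $\bar u(T,\cdot)$ are homotopic.
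\item[(b)] There exists $f\in C_c^\infty((0,T)\times\omega;\R^m)$ such that the solution of \eqref{eq:control}--\eqref{eq:bc} exists on $[0,T]$, is smooth on $(0,T]\times M$, and coincides with $\bar u$ for $t$ close to $T$.
\end{itemize}
\end{thm}

There is no condition on the dimension, on the geometry of $M$ or $\omega$, on the time, or on the size of the data. Taking $\bar u$ stationary, one reaches every harmonic map homotopic to $u_0$. For the targets \eqref{eq:target}, this answers both questions of \cite{CX} recalled above. The theorem extends to all rougher data that the free flow regularizes, such as $H^1$ data on $\mathbb T^1$.

\subsubsection{\textbf{Small-time global approximate controllability}}
Because of the smoothing effect, arbitrary states cannot be reached exactly. They can however be approached, and this is the main step towards Theorem \ref{thm:exact}.

\begin{thm}\label{thm:approx}
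Let $T>0$ and $\varepsilon>0$. Let $u_0,u_1\in\mathbf H$ be homotopic, with $u_1$ smooth. There exists $f\in C_c^\infty((0,T)\times\omega;\R^m)$ such that the solution of \eqref{eq:control}--\eqref{eq:bc} exists on $[0,T]$, is smooth on $(0,T]\times M$, and satisfies $\|u(T)-u_1\|_{\mathbf H}\leq\varepsilon$.
\end{thm}

\subsubsection{\textbf{Prevention of blow-up}}

\begin{cor}\label{cor:blowup}
For every $u_0\in\mathbf H$ there is a smooth bounded control, supported in $(0,+\infty)\times\omega$, for which the solution of \eqref{eq:control}--\eqref{eq:bc} is global, smooth for $t>0$, and periodic in time for $t\geq1$.
\end{cor}

The corollary also holds in homotopy classes that contain no harmonic map. In the opposite direction, if some free solution in the class of $u_0$ blows up, then Theorem \ref{thm:exact} steers $u_0$ onto it as shortly before its singular time as we wish.

\subsection{The strategy for the proof}
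We follow the philosophy of Coron's return method \cite{Coron} and use a large special solution with a favorable linearization. Consider the sphere for simplicity.

\begin{itemize}
\item[Step 1.] \emph{Start with a force acting everywhere.} Any smooth homotopy solves the equation with some force. We move the support of this force into $\omega$ in finitely many local steps, each of which changes the final state very little. This scheme is modeled on the bump method of Oka theory \cite{Gromov}.

\item[Step 2.] \emph{Send a thermal wave along a geodesic.} If $\gamma$ is a geodesic and $\theta$ solves the heat equation, then $\gamma(\theta)$ solves the flow. This fact is the basis of the small-time results of \cite{CX}. In variables rescaled by a large factor, we take a wave with
\[
|\nabla\theta|^2\approx V:=e^{2y}\sin^2(y+2t).
\]
Here $\{y>0\}$ is the region from which the force is to be removed.

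\item[Step 3.] \emph{Use the instability of the wave.} Perturbations normal to $\gamma$ are governed by $\partial_t-\Delta-V$, which is violently unstable. However,
\[
(\partial_t-2\partial_y)V=-4V.
\]
This sign gives a positive commutator, and hence a Carleman estimate in which the large potential helps. Between two consecutive zeros of $V$, the Carleman weight can moreover be lowered by an arbitrarily large constant. As a result, a source near $y=0$ can be absorbed by a solution that decays on both sides, at any prescribed exponential rate as $y\to+\infty$. This decay beats the growth of the nonlinear terms.

\item[Step 4.] \emph{Glue the wave to the given solution.} This requires the solution to be close to a great circle near $y=0$. That is always true for a great circle depending on $(t,x)$. Finitely many thin waves remove the dependence on $(t,x)$, and a last wave then crosses the whole region.

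\item[Step 5.] \emph{Conclude by local controllability.} This step relies on the estimate of Fursikov and Imanuvilov \cite{FI}.
\end{itemize}

High-frequency controls were recently used for the Navier--Stokes equations in \cite{HLZ}. There they produce a mean drift, which is a different mechanism.

\subsection{The organization of the paper}
Section \ref{sec:prep} collects standard facts. Section \ref{sec:wave} contains Steps 2 and 3. Section \ref{sec:approx} contains Steps 1 and 4, and proves Theorem \ref{thm:approx}. Theorem \ref{thm:exact} and Corollary \ref{cor:blowup} are proved in Section \ref{sec:exact}.

\subsection{Some further questions}
\begin{itemize}
\item We do not treat general compact targets. We use that the Jacobi operator is parallel and nonnegative along geodesics, and that the universal cover is homogeneous. Does Theorem \ref{thm:exact} hold without \eqref{eq:target}?
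\item Our controls are very large, and we give no estimate of their cost. What is the optimal cost as $T\to0$?
\end{itemize}

\section{Preliminary part}\label{sec:prep}

We write $\langle s\rangle=(1+|s|^2)^{1/2}$. For noninteger $s$, $C^s$ denotes the parabolic H\"older space of order $s$ in $x$ and $s/2$ in $t$. For an interval $I$ we set $\mathcal X_I=L^q(I;W^{2,q}(M))\cap W^{1,q}(I;L^q(M))$. This space embeds into $C(\bar I;W^{2-2/q,q}(M))$.

\subsection{Trajectories and continuous dependence}

\begin{defn}
A \emph{trajectory} is an $\cN$-valued map $u\in\mathcal X_{[0,T]}$ that satisfies \eqref{eq:bc} and whose force $\partial_tu-\tau(u)$ belongs to $C_c^\infty((0,T)\times M^\circ)$. The support of the force is denoted by $\cD(u)$.
\end{defn}

By standard parabolic theory \cite{LSU}, trajectories are smooth on $(0,T]\times M$. Also, every $u_0\in\mathbf H$ generates a free solution for a short time, and this solution is smooth for $t>0$.

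\begin{lem}\label{lem:dep}
Let $U:[t_1,T]\times M\to\cN$ be smooth and satisfy \eqref{eq:bc}, and set $f=\partial_tU-\tau(U)$. Let $e_i(t,x,u)\in T_u\cN$ be finitely many smooth fields. For $h=(h^i)$ small in $L^q$, the problem
\[
\partial_tu-\tau(u)=f^{u^\perp}+\sum_ih^ie_i(t,x,u),\qquad u(t_1)=U(t_1),
\]
with \eqref{eq:bc}, has a solution $U_h\in\mathcal X_{[t_1,T]}$. It depends continuously on $h$, and $U_0=U$. If $h$ is small in $C^{3/2}$ and supported in a fixed compact subset of $(t_1,T)\times M^\circ$, then $\|U_h-U\|_{C^{7/2}}\leq C\|h\|_{C^{3/2}}$.
\end{lem}

\begin{proof}
Write $u=\exp_Uz$, where $z$ is a section of $U^*T\cN$. The problem becomes
\begin{equation}\label{eq:z}
\cL z=\mathcal Q(t,x,z,\nabla z)+\sum_ih^i\tilde e_i(t,x,z),
\end{equation}
with $z(t_1)=0$ and homogeneous Dirichlet or Neumann conditions. Here $\cL$ is linear, with smooth coefficients and principal part $\partial_t-\Delta$. The function $\mathcal Q$ is smooth and vanishes to second order at $(z,\nabla z)=0$. We conclude by the $L^q$ and Schauder theories of $\cL$ and the implicit function theorem.
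\end{proof}

\subsection{Coordinates near a maximal flat}
We use the following facts from \cite[Chapters IV and V]{Helgason}. Let $\Pi:\tilde\cN\to\cN$ be the universal cover. By \eqref{eq:target}, $\tilde\cN$ is the product of a Euclidean space and a compact symmetric space. Its transvection group $G$ acts transitively, and is the product of a vector group and a compact group.

Fix $o\in\tilde\cN$ and identify $T_o\tilde\cN$ with the subspace $\mathfrak p$ of the Cartan decomposition. Let $\fa\subset\mathfrak p$ be a maximal abelian subspace. The Jacobi operators $\operatorname{Rm}(\cdot,a)a=-(\operatorname{ad}a)^2$, $a\in\fa$, commute. In a suitable orthonormal basis of $\fa^\perp$ they are diagonal with entries $\alpha_j(a)^2$, where the $\alpha_j$ are nonzero real linear forms on $\fa$. We fix $H\in\fa$ such that $\alpha_j(H)\neq0$ for all $j$, and we set
\[
E(v)=e^a\cdot\exp_o(w),\qquad v=(a,w)\in\fa\times\fa^\perp.
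\]
For $\Sph^k$ with $k\geq2$, one has $\fa=\R$, $\alpha_j(a)=a$, and
\[
E(a,w)=\Big(\cos|w|\cos a,\ \cos|w|\sin a,\ \frac{\sin|w|}{|w|}w\Big).
\]

\begin{lem}\label{lem:flat}
There is $\delta_0\in(0,1)$ such that $E$ is a local diffeomorphism on $\{|w|<2\delta_0\}$, and the following hold.

\noindent(i) The Christoffel symbols $\Gamma$ of the pulled-back metric depend only on $w$, and
\begin{equation}\label{eq:Gamma}
\Gamma(w)(v',v')=\big(0,(\alpha_j(a')^2w_j)_j\big)+\mathcal R(w)(v',v'),\qquad v'=(a',w').
\end{equation}
Here $\mathcal R$ is a sum of monomials $w_iw_jv'_kv'_l$ and $w_iw'_jv'_l$, with coefficients that are smooth functions of $w$.

\noindent(ii) Let $\delta>0$. For $g$ in a neighborhood of the identity of $G$ and $|w|<\delta_0$, one has $gE(v)=E(\tilde v)$, where $\tilde v$ is smooth in $(g,v)$ and $|\tilde v-v|\leq\delta/2$.
\end{lem}

\begin{proof}
Since $E(a+a',w)=e^{a'}E(a,w)$, the metric does not depend on $a$. Along $s\mapsto\exp_o(sw)$, the Killing field generated by $a'\in\fa$ is the Jacobi field with initial value $a'$ and zero initial derivative. Hence the metric is Euclidean up to $O(|w|^2)$, and the squared length of the field $a'$ is
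\[
|a'|^2-\sum_j\alpha_j(a')^2w_j^2+O(|w|^3|a'|^2).
\]
In particular $\Gamma(0)=0$. As $a'$ is a Killing field, $\Gamma(w)(a',a')$ is $-\frac12$ times the gradient of this squared length. This proves (i).

For (ii), write $gE(a,w)=e^a(e^{-a}ge^a)E(0,w)$. By the structure of $G$, the conjugates $e^{-a}ge^a$ tend to the identity with $g$, uniformly in $a$. It remains to apply the local inverse of $E$ near the origin.
\end{proof}

\subsection{Two integral identities}
Let $B$ be a time-dependent vector field and let $W$ be a function. Set
\[
Z=\partial_t+B\cdot\nabla,\qquad\cA=Z+\tfrac12\dv B,\qquad\cS=-\Delta-W.
\]
Below, $z$ is real, smooth and compactly supported. Integrals and the norm $\|\cdot\|$ of $L^2$ are taken in space-time. Expanding the square and integrating $-2\langle\cS z,\cA z\rangle$ by parts, we get
\begin{multline}\label{eq:comm}
\|(\cS-\cA)z\|^2=\|\cS z\|^2+\|\cA z\|^2\\
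+\int\Big(-2\langle\nabla_{\nabla z}B,\nabla z\rangle-(ZW)z^2+\tfrac12(\Delta\dv B)z^2\Big).
\end{multline}
For any smooth function $\gamma$ we also have
\begin{equation}\label{eq:mult}
\int\gamma|\nabla z|^2=\int\gamma z\,\cS z+\int\big(\gamma W+\tfrac12\Delta\gamma\big)z^2.
\end{equation}
Finally, for $L=\partial_t-\Delta-V$ and a weight $\varphi$, the adjoint of $e^{-\varphi}Le^\varphi$ is
\begin{equation}\label{eq:conj}
L_\varphi^*=-\partial_t-\Delta+2\nabla\varphi\cdot\nabla+\Delta\varphi+\varphi_t-|\nabla\varphi|^2-V.
\end{equation}

\section{The thermal wave and the linearized equation}\label{sec:wave}

Fix normal coordinates $x=(x^1,\dots,x^n)$ on a geodesic ball of radius $5r$ contained in $M^\circ$, and set $d=|x|$. Fix a time $t_0$ with $[t_0-2r^2,t_0+2r^2]\subset(0,T)$. In local formulas, time is counted from $t_0$. Define
\begin{gather*}
\cC=\{|t|\leq2r^2,\ d\leq3r\},\qquad\cC^-=\cC\cap\{x^1\leq r/4\},\\
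\psi=2r-t^2/r^3-\tilde d(x),\qquad\cK_c=\{\psi\geq c\}\quad(0\leq c\leq r/2).
\end{gather*}
Here $\tilde d\geq d$ is smooth and equals $d$ for $d\geq r/10$. Each $\cK_c$ is a compact subset of the interior of $\cC$.

Let $\mu$ be a large parameter, and set
\begin{gather*}
y=\mu(\psi-c),\qquad\ell=(\log\mu)^2,\\
\Omega_j=\{x^1>r/(8-j),\ y>-(5-j)\ell\}\quad(j=0,1,2).
\end{gather*}
Thus $\Omega_2\Subset\Omega_1\Subset\Omega_0\subset\cC$, and $-5\ell<y\leq2r\mu$ on $\Omega_0$.

Unless otherwise stated, derivatives, integrals and norms are now taken in the \emph{rescaled variables} $\bx=(\mu^2t,\mu x)$, with the metric $\mu^2g_M$. In these coordinates the metric is uniformly elliptic and has bounded derivatives. We call a quantity \emph{slow} if it is bounded in $C^6$ in the original variables, uniformly in $\mu$. For a vector field this refers to its components in the rescaled coordinates. The rescaled derivatives of order $j\leq6$ of a slow quantity are $O(\mu^{-j})$. On $\Omega_0$, the field $\mathbf e=\nabla y$ is slow and independent of time, and
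\[
|\mathbf e|=1,\qquad\nabla_{\mathbf e}\mathbf e=0,\qquad\mu\,\partial_ty\text{ is slow}.
\]
In this section, constants depend only on $M$, $\cN$ and $\cC$. They do not depend on $c$ or $\mu$, and all statements hold for $\mu$ large.

\subsection{Part 1: construction of the wave}

\begin{lem}\label{lem:wave}
There are smooth real functions $\theta,\xi$ on $\Omega_0$ such that $\partial_t\theta=\Delta\theta$ and $\xi-(2\mu^2t-\mu d)$ is slow, with the following properties. Set
\[
X=\nabla\theta,\qquad\nu=\frac{\partial_t\xi}{\partial_{\mathbf e}\xi}=2+O(\mu^{-1}),\qquad Z_0=\partial_t-\nu\,\partial_{\mathbf e}.
\]
\begin{itemize}
\item[(a)] The derivatives of $\theta$ of order $0$ to $5$ are $O(e^y)$, and $e^y|\sin\xi|\leq C|X|$.
\item[(b)] $\nabla_{Z_0}X=-2X+O(|X|/\mu)$.
\item[(c)] $\nabla_{\mathbf e}X=(1+\cot\xi)X+O(|X|/\mu)$ on any set where $|\sin\xi|$ is bounded below.
\end{itemize}
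\end{lem}

The error in (b) is relative to $|X|$, even where $\sin\xi=0$. In a curved geometry this requires a slight tilt of the wave, which is provided by the parameter $\lambda$ below.

\begin{proof}
Steps 1 and 2 are written in the original variables.

\emph{Step 1. Time-harmonic solutions.} Let $\mathcal T=2\partial_d+\Delta d$, which is a skew-symmetric operator. For $\kappa\in\mathbb C\setminus\{0\}$, the function $e^{-\kappa d}A$ lies in the kernel of $\Delta-\kappa^2$ if and only if $(\mathcal T-\kappa^{-1}\Delta)A=0$. Let $J$ be the volume density in polar coordinates, so that $\Delta d=\partial_d\log J$. On $\{x^1>0\}$ set
\[
A_0=J^{-1/2}e^{i\lambda x^2/x^1},
\]
where $\lambda$ is a real constant and the exponential is omitted if $n=1$. Then $\mathcal TA_0=0$. We solve $\mathcal TA_{j+1}=\Delta A_j$ by integration along the rays from $d=r$.

Let $|\kappa|>1$ and $|\arg\kappa|<\pi/3$. On $\{x^1>r/10,\ d<4r\}$, consider the Dirichlet problem
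\[
(\mathcal T-\kappa^{-1}\Delta)A'=\kappa^{-k-1}\Delta A_k,\qquad A'\in H_0^1.
\]
The real part of its quadratic form is at least $\|\nabla A'\|_{L^2}^2/(2|\kappa|)$. By the Lax--Milgram theorem there is a unique solution. It is holomorphic in $\kappa$ and is $O(|\kappa|^{-k})$ in $H^1$. Each further interior derivative costs a factor $|\kappa|$. We fix $k$ large and set $A=\sum_{j\leq k}\kappa^{-j}A_j+A'$. Then $(\mathcal T-\kappa^{-1}\Delta)A=0$, and
\[
A(\cdot,\kappa)=A_0+O(|\kappa|^{-1})\quad\text{in }C^8(\{x^1\geq r/9,\ d\leq3r\}).
\]

\emph{Step 2. Localization in time.} Let $\kappa(s)=(1+i)\mu\sqrt{1+s/(2\mu)}$, so that $\kappa(s)^2=2i\mu^2+i\mu s$. The function
\[
\Theta=e^{\mu(2r-c)}\Big(\frac{\mu r^3}{4\pi}\Big)^{1/2}\int_{-20/r}^{20/r}e^{-\mu r^3s^2/4}\,e^{\kappa(s)^2t-\kappa(s)d}A(x,\kappa(s))\,ds
\]
solves the heat equation. Set $s_*=2it/r^3$. Completing the square gives
\begin{gather*}
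\Theta=e^{y+i(2\mu^2t-\mu d)}\mathsf A_\mu,\\
\mathsf A_\mu=\Big(\frac{\mu r^3}{4\pi}\Big)^{1/2}\int_{-20/r}^{20/r}e^{-\mu r^3(s-s_*)^2/4}\,e^{((1+i)\mu-\kappa(s))d}A(x,\kappa(s))\,ds.
\end{gather*}
The factor following the Gaussian is holomorphic in $s$. It converges in $C_x^8$ to $A_0e^{-(1+i)sd/4}$, locally uniformly in $s\in\mathbb C$.

For complex $|t|\leq3r^2$ we have $|s_*|\leq6/r$. We move the contour to the horizontal segment through $s_*$. The two vertical sides contribute exponentially small terms, and on the segment the Gaussian is an approximate identity. Hence
\[
\mathsf A_\mu\longrightarrow A_0\,e^{(1-i)td/(2r^3)}.
\]
By Cauchy's formula in $t$, this convergence holds with all derivatives of order at most $8$, for $|t|\leq2r^2$.

\emph{Step 3. Conclusion.} Let $\theta=\operatorname{Im}\Theta$. The limit of $\mathsf A_\mu$ has a smooth logarithm. In the rescaled variables we can therefore write
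\[
\nabla\Theta=\mathsf r\,e^{y+i\xi}(\mathbf e+\mu^{-1}\Xi).
\]
Here $\mathsf r>0$, the functions $\log\mathsf r$ and $\xi-(2\mu^2t-\mu d)$ are slow, and $\Xi$ is a slow complex vector field orthogonal to $\mathbf e$. This gives (a) and (c).

Since $Z_0\xi=0$, $\nabla_{Z_0}\mathbf e=0$ and $Z_0(y+\log\mathsf r)=-2+O(\mu^{-1})$, we have
\begin{equation}\label{eq:ZX}
\nabla_{Z_0}X=(-2+O(\mu^{-1}))X+\mu^{-1}\mathsf r\,e^y\operatorname{Im}(e^{i\xi}\nabla_{Z_0}\Xi).
\end{equation}
If $n=1$, then $\Xi=0$ and (b) follows. Let $n\geq2$, and denote by $\nabla'$ the angular gradient in the original variables. The field $\Xi$ converges to $\nabla'A_0/((1+i)A_0)$, whose imaginary part is
\[
\tfrac14\nabla'\log J+\tfrac\lambda2\nabla'(x^2/x^1).
\]
We fix $\lambda$ so large that this field is bounded away from zero. The identity
\[
|X|^2=\mathsf r^2e^{2y}\big(\sin^2\xi+\mu^{-2}|\operatorname{Im}(e^{i\xi}\Xi)|^2\big)
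\]
then gives $e^y\leq C\mu|X|$ everywhere. The last term of \eqref{eq:ZX} is $O(\mu^{-2}e^y)$, so (b) follows.
\end{proof}

\subsection{Part 2: two Carleman estimates}
We prove, for two operators and two weights, the inequality
\begin{equation}\label{eq:carleman}
\int\jy^{-3/2}(z^2+|\nabla z|^2)\leq C\|L_\varphi^*z\|^2\qquad\forall z\in C_c^\infty(\Omega_0).
\end{equation}
The first estimate is a classical convexity argument. It will be used for the component $a$.

\begin{lem}\label{lem:heat}
There are a constant $b_->0$ and a function $\Phi(y)$, with $\Phi(0)=0$ and $b_-\leq\Phi'\leq1/4$ on $\Omega_0$, such that \eqref{eq:carleman} holds for $L=\partial_t-\Delta$ and $\varphi=\Phi(y)$.
\end{lem}

\begin{proof}
Fix $C_0\geq1$ with $4|\nabla\mathbf e|\leq C_0/\mu$. Let $\beta:\R\to(1,2)$ be such that $\beta'(s)$ is a positive multiple of $\langle s\rangle^{-3/2}$. For a large constant $D$, set
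\[
\Phi'(y)=b(y)=\tfrac18e^{C_0(y/\mu-2r)}\beta(y/D).
\]
Then $b_-:=e^{-2rC_0}/16\leq b\leq1/4$, and
\[
b'\geq C_0b/\mu,\qquad b'\geq c_D\jy^{-3/2},\qquad|b''|+|b'''|\leq C(D^{-1}+\mu^{-1})b',
\]
with $c_D>0$. Take $B=-2b\mathbf e$ and $W=b^2$. We have $-2\langle\nabla_{\nabla z}B,\nabla z\rangle\geq-C_0b|\nabla z|^2/\mu$. For $D$ and $\mu$ large, we also have
\[
-ZW+\tfrac12\Delta\dv B=4b^2b'-2bb'\partial_ty-\Delta(b'+b\Delta y)\geq3b^2b'.
\]
By \eqref{eq:mult} with $\gamma=b$, one has $\int b|\nabla z|^2\leq2\int b^3z^2+C\|\cS z\|^2$. Hence \eqref{eq:comm} gives
\[
\|(\cS-\cA)z\|^2\geq\tfrac12\|\cS z\|^2+\int b^2b'z^2.
\]
Using \eqref{eq:mult} with $\gamma=b'$, we get $\int b'(z^2+|\nabla z|^2)\leq C\|(\cS-\cA)z\|^2$. Finally, $L_\varphi^*-(\cS-\cA)=\varphi_t=O(\mu^{-1})$. This term is absorbed because $b'\geq b_-/\mu$.
\end{proof}

The second weight is built from the following periodic function.

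\begin{lem}\label{lem:p}
There are smooth $\pi$-periodic functions $p$, vanishing near $\pi\mathbb Z$ and with mean value $\bar p$ as negative as we wish, such that $p_1:=\frac12+(1+\cot\xi)p$ satisfies
\[
p_1\geq0\qquad\text{and}\qquad p_1+p'\geq0.
\]
\end{lem}

\begin{proof}
Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $[0,\pi/4]$ and to $1$ on $[\pi/2,\pi]$. For $0<\iota<\pi/8$, let $\chi_\iota$ be smooth and nonincreasing, equal to $1$ on $[0,\pi-2\iota]$ and to $0$ on $[\pi-\iota,\pi]$. On $(0,\pi)$ set
\[
p=-\frac{c_0\chi_0\chi_\iota}{e^\xi\sin\xi},\qquad\text{so that}\qquad p'+(1+\cot\xi)p=-\frac{c_0(\chi_0\chi_\iota)'}{e^\xi\sin\xi}\geq-\frac{c_0\chi_0'}{e^\xi\sin\xi}.
\]
The product $(1+\cot\xi)p$ is nonnegative on $[3\pi/4,\pi)$ and is $O(c_0)$ elsewhere. Both inequalities therefore hold for a small $c_0>0$ independent of $\iota$. Since $1/\sin\xi$ is not integrable at $\pi$, we have $\bar p\to-\infty$ as $\iota\to0$.
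\end{proof}

Set $K=n+5$. We fix $p$ such that
\begin{equation}\label{eq:Lambda}
\Lambda:=-1-\bar p-K\geq K+3.
\end{equation}
Let $Q(\bx)$ be the unit cube centered at $\bx$. For a positive function $\sigma$ of $y$, define
\[
\|F\|_{s,\sigma}=\sup_{\bx\in\Omega_0}\sigma(y(\bx))^{-1}\|F\|_{C^s(Q(\bx))}.
\]
We consider the potentials
\begin{equation}\label{eq:V}
V=|\alpha X+Y|^2,\qquad\supp Y\subset\Omega_2\cap\{y\geq-2\},\qquad\|Y\|_{5/2,e^{y/2}}\leq\delta_1,
\end{equation}
where $\alpha$ is one of the numbers $\alpha_j(H)$. The next estimate is the core of the paper.

\begin{prop}\label{prop:carleman}
There are $\delta_1>0$ and a smooth weight $\varphi$, with $|\nabla\varphi|\leq C$ and
\[
\tfrac32y\leq\varphi\leq y\quad(y\leq0),\qquad\varphi=-(\Lambda+K)y+O(1)\quad(y\geq0),
\]
such that \eqref{eq:carleman} holds for $L=\partial_t-\Delta-V$ whenever $V$ satisfies \eqref{eq:V}.
\end{prop}

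\begin{proof}
Fix a smooth function $g:\R\to[0,1]$, with $g=0$ on $[0,+\infty)$ and $g(y)=(2-y)^{-1/2}$ for $y\leq-1$. Then $|g'''|\leq g'$ for $y\leq-1$. Let $\varrho(y)\in[0,1]$ be a fixed smooth function of $y/D$, equal to $0$ for $y\leq D$ and to $1$ for $y\geq2D$. For a small $\varepsilon_0>0$, set
\[
b_0=1+\varepsilon_0g(y),\qquad b=b_0+\varrho(y)p(\xi),\qquad B=-\nu b\,\mathbf e,\qquad W=V+b_0^2.
\]
Until $\varepsilon_0$ is fixed, constants do not depend on $\varepsilon_0$, $D$ or $\delta_1$. Let
\[
V_0=\alpha^2|X|^2,\qquad\gamma_1=\frac{e^{2y}}{1+e^{2y}},\qquad\gamma_0=e^y\gamma_1^{1/2},
\]
and introduce
\begin{gather*}
I_0=\|\cS z\|^2+\int V_0z^2,\qquad I_1=\int(\gamma_0z^2+\gamma_1|\nabla z|^2),\\
I_2=\int\jy^{-3/2}(z^2+|\nabla z|^2).
\end{gather*}
Note that $\gamma_1\leq\gamma_0\leq e^{2y}$. The function $\gamma_0$ is comparable to $e^{2y}$ for $y\leq0$, and to $e^y$ for $y\geq-2$. Hence
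\begin{equation}\label{eq:VV0}
|V-V_0|\leq C\delta_1(V_0+\gamma_0).
\end{equation}

\emph{Step 1. We show that $I_1\leq CI_0$.} By \eqref{eq:mult} and \eqref{eq:VV0},
\[
\int\gamma_1|\nabla z|^2\leq CI_0+C\int\gamma_0z^2.
\]
On the other hand, $\partial_{\mathbf e}\xi=1+O(\mu^{-1})$ gives
\[
\dv(\gamma_0\sin\xi\cos\xi\,\mathbf e)\geq\tfrac12\gamma_0-C\gamma_0\sin^2\xi.
\]
We multiply by $z^2$, integrate by parts, and use $e^y|\sin\xi|\leq CV_0^{1/2}$. This yields
\[
\int\gamma_0z^2\leq CI_0+CI_0^{1/2}\Big(\int\gamma_1|\nabla z|^2\Big)^{1/2}.
\]
The two inequalities together prove the claim.

\emph{Step 2. The commutator.} We estimate the integrand of \eqref{eq:comm}. First,
\[
\nabla b=(\varepsilon_0g'+\varrho'p+\varrho p')\mathbf e+O(\mu^{-1}).
\]
Since $g'\geq0$ outside $[-1,0]$, we get
\begin{equation}\label{eq:t1}
-2\langle\nabla_{\nabla z}B,\nabla z\rangle\geq4\varrho p'(\partial_{\mathbf e}z)^2-C\big((\varepsilon_0+D^{-1})\gamma_1+\mu^{-1}\big)|\nabla z|^2.
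\end{equation}

Next, $Z=Z_0-\nu(\varepsilon_0g+\varrho p)\partial_{\mathbf e}$, and $|\sin\xi|$ is bounded below on the support of $p$. Lemma \ref{lem:wave} therefore gives
\[
\nabla_ZX=-2\big(1+\varrho(p_1-\tfrac12)\big)X+O(|X|/\mu)+O(\varepsilon_0e^y\mathbf 1_{y\leq0}).
\]
Since $|Y|+|\nabla_ZY|\leq C\delta_1\gamma_0^{1/2}$, it follows that
\begin{equation}\label{eq:t2}
-ZV\geq(2+4\varrho p_1)V_0-C(\varepsilon_0+\delta_1+\mu^{-1})(V_0+\gamma_0).
\end{equation}

The remaining coefficient is $-Z(b_0^2)+\frac12\Delta\dv B$. For $y\leq-1$ it equals $\varepsilon_0(4b_0^2g'-g''')+O(\mu^{-1})$. For $-1\leq y\leq D$ it is $O(\varepsilon_0+\mu^{-1})$. For $y\geq D$ it is bounded, hence it is $O(e^{-D}\gamma_0)$. Thus
\begin{equation}\label{eq:t3}
-Z(b_0^2)+\tfrac12\Delta\dv B\geq\varepsilon_0g'\mathbf 1_{y\leq-1}-C(\varepsilon_0+e^{-D})\gamma_0-C\mu^{-1}.
\end{equation}

By Lemma \ref{lem:p}, the main terms of \eqref{eq:t1} and \eqref{eq:t2} satisfy
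\[
4\varrho p'(\partial_{\mathbf e}z)^2+(2+4\varrho p_1)V_0z^2\geq2V_0z^2-4\varrho p_1(|\nabla z|^2-V_0z^2).
\]
The function $\varrho p_1$ has bounded derivatives and is supported in $\{y\geq D\}$. So \eqref{eq:mult} and \eqref{eq:VV0} give
\[
\Big|\int\varrho p_1(|\nabla z|^2-V_0z^2)\Big|\leq C(e^{-D/2}+\delta_1)(I_0+I_1).
\]
We insert these bounds in \eqref{eq:comm} and use Step 1. If $\varepsilon_0$, $\delta_1$, $D^{-1}$ and $\mu^{-1}$ are small enough, we obtain
\[
\|(\cS-\cA)z\|^2\geq\tfrac12I_0+\varepsilon_0\int_{y\leq-1}g'z^2-\frac C\mu\int(z^2+|\nabla z|^2).
\]

We now fix $\varepsilon_0\leq1/2$. By \eqref{eq:mult} with $\gamma=\jy^{-3/2}$, the first two terms on the right control $I_1+I_2$. Since $y>-5\ell$, the last term is at most $C\ell^{3/2}\mu^{-1}(I_1+I_2)$ in absolute value. Therefore
\begin{equation}\label{eq:model}
I_1+I_2\leq C\|(\cS-\cA)z\|^2,
\end{equation}
with $C$ independent of $D$.

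\emph{Step 3. The weight.} Let $P$ be a periodic primitive of $p-\bar p$, and set
\[
\varphi=\int_0^y\big(b_0(s)+\bar p\,\varrho(s)\big)\,ds+\varrho(y)P(\xi).
\]
Then $\nabla\varphi=(b+\varrho'P)\mathbf e+O(\mu^{-1})$. By \eqref{eq:conj},
\[
L_\varphi^*-(\cS-\cA)=(2\nabla\varphi+B)\cdot\nabla+\big(\varphi_t+\Delta\varphi+\tfrac12\dv B+b_0^2-|\nabla\varphi|^2\big).
\]
For $y\leq D$ both coefficients are $O(\mu^{-1})$. For $y\geq D$ the first is $O(D^{-1}+\mu^{-1})$ and the second is bounded. Hence
\[
\|L_\varphi^*z-(\cS-\cA)z\|^2\leq C(D^{-2}+e^{-D}+\ell^{3/2}\mu^{-2})(I_1+I_2).
\]
We fix $D$ large and deduce \eqref{eq:carleman} from \eqref{eq:model}. The bounds on $\varphi$ follow from its definition and \eqref{eq:Lambda}.
\end{proof}

\subsection{Part 3: solvability with pointwise bounds}
We turn \eqref{eq:carleman} into an existence result by the usual duality argument \cite{Hormander}. The volume of $\Omega_0$ tends to infinity with $\mu$, so we need a uniformly local version.

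\begin{lem}\label{lem:dual}
Assume \eqref{eq:carleman} and $|\nabla\varphi|\leq C$. Let $\Omega\subset\Omega_0$ be open, and let $|F|\leq\jy^{-K}e^\varphi$ on $\Omega$. There is a distributional solution of $Lw=F$ in $\Omega$ such that $\|e^{-\varphi}w\|_{L^2(Q\cap\Omega)}\leq C$ for every unit cube $Q$.
\end{lem}

\begin{proof}
Let $Q_j$ be the cubes of the integer lattice that meet $\Omega$. Choose $\bx_j\in Q_j\cap\Omega$ and write $y_j=y(\bx_j)$. For a large constant $D$, set
\[
D_j=D\langle y_j\rangle,\qquad\varphi_j=\varphi-(n+2)\log\big\langle(\bx-\bx_j)/D_j\big\rangle.
\]
The operator $L_{\varphi_j}^*-L_\varphi^*$ contains only spatial derivatives of order at most one. Since $y$ is uniformly Lipschitz, its coefficients are bounded by
\[
C(D_j+|\bx-\bx_j|)^{-1}\leq CD^{-1/4}\jy^{-3/4}.
\]
We fix $D$ so large that \eqref{eq:carleman} holds for every $\varphi_j$, with a uniform constant. By the Hahn--Banach theorem there is $w_j$ with $Lw_j=\mathbf 1_{Q_j}F$ in $\Omega$ and
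\[
\|e^{-\varphi_j}w_j\|\leq C\|\jy^{3/4}e^{-\varphi_j}\mathbf 1_{Q_j}F\|\leq C\langle y_j\rangle^{1-K}.
\]
It follows that
\[
\|e^{-\varphi}w_j\|_{L^2(Q(\bx)\cap\Omega)}\leq C\langle y_j\rangle^{n+3-K}\langle\bx-\bx_j\rangle^{-n-2}.
\]
These bounds are summable over $\mathbb Z^{n+1}$, so $w=\sum_jw_j$ has the required properties.
\end{proof}

From now on, $\chi:\R\to[0,1]$ is a fixed smooth function equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,+\infty)$. We define
\[
\sigma_1=e^{\Phi},\qquad\rho_1=\jy^{-K}\sigma_1,\qquad
(\sigma_2,\rho_2)=\begin{cases}(\sigma_1,\rho_1)&\text{if }y\leq0,\\(e^{-\Lambda y},e^{(2-2\Lambda)y})&\text{if }y\geq0.\end{cases}
\]

\begin{prop}\label{prop:linear}
Let $L_1=\partial_t-\Delta$ and $L_2=\partial_t-\Delta-V$, with $V$ as in \eqref{eq:V}. Let $i\in\{1,2\}$, and let $F\in C^{3/2}$ be supported in $\Omega_2$. There exists $w$, supported in $\Omega_1$, such that
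\[
L_iw=F\ \text{ in }\Omega_2,\qquad\|w\|_{7/2,\sigma_i}\leq C\|F\|_{3/2,\rho_i}.
\]
\end{prop}

\begin{proof}
We may assume that $\|F\|_{3/2,\rho_i}=1$. We use the following interior estimate. If $(\partial_t-\Delta-V)w=F$ in the doubled cube $2Q$, and $\|V\|_{C^{3/2}(2Q)}\leq N^2$ with $N\geq1$, then
\begin{equation}\label{eq:schauder}
\|w\|_{C^{7/2}(Q)}\leq CN^K\big(\|w\|_{L^2(2Q)}+\|F\|_{C^{3/2}(2Q)}\big).
\end{equation}
This is the usual estimate, rescaled to parabolic cylinders of radius comparable to $1/N$. The rescaling costs $N^{7/2+(n+2)/2}\leq N^K$.

Lemmas \ref{lem:heat} and \ref{lem:dual} give a solution of $L_1w_1=F$ in $\Omega_0$. By \eqref{eq:schauder}, its $C^{7/2}$ norm is $O(\sigma_1)$ on the unit cubes meeting $\Omega_1$. For $i=1$, it remains to multiply $w_1$ by a cutoff equal to $1$ on $\Omega_2$ and supported well inside $\Omega_1$.

Let $i=2$. Since $\rho_2\leq C\rho_1$, the function $w_1$ is still available. Set $F_2=F-L_2(\chi(y)w_1)$. It equals $Vw_1=O(e^{2y})$ for $y\leq-2$, it equals $F$ for $y\geq-1$, and it is bounded in between. By \eqref{eq:Lambda}, $|F_2|\leq C\jy^{-K}e^\varphi$ on $\Omega_1$, where $\varphi$ is the weight of Proposition \ref{prop:carleman}. Lemma \ref{lem:dual} gives $w_2$ with $L_2w_2=F_2$ in $\Omega_1$.

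The function $w=\chi(y)w_1+w_2$ solves $L_2w=F$ in $\Omega_1$. Its $L^2$ norm on unit cubes is $O(\sigma_1)$ for $y\leq0$, and $O(e^{-(\Lambda+K)y})$ for $y\geq0$. We apply \eqref{eq:schauder} with $N=C(1+e^y)$ and cut off as before.
\end{proof}

\section{Global approximate controllability}\label{sec:approx}

We say that a trajectory $U'$ is an \emph{$\varepsilon$-modification} of a trajectory $U$ if $U'(0)=U(0)$ and $\|U'(T)-U(T)\|_{\mathbf H}\leq\varepsilon$. Theorem \ref{thm:approx} follows from a local statement.

\begin{prop}\label{prop:local}
Let $\cC$, $\cC^-$ and $\cK_0$ be as in Section \ref{sec:wave}. For every $\varepsilon>0$, every trajectory $U$ has an $\varepsilon$-modification $U'$ such that
\[
\cD(U')\subset(\cD(U)\setminus\cK_0)\cup\cC^-.
\]
\end{prop}

We first deduce the theorem, and then prove the proposition.

\subsection{Part 1: sweeping the force into the control region}

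\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $u$ evolve freely up to a small time $t_1>0$. Choose a smooth $U:[t_1,T]\times M\to\cN$ that satisfies \eqref{eq:bc} and joins $u(t_1)$ to $u_1$. To obtain it, smooth a continuous homotopy in $\R^m$, restore \eqref{eq:bc} by a uniformly small correction in a thin collar, and project onto $\cN$.

The force of $U$ can be approximated in $L^q$ by elements of $C_c^\infty((t_1,T)\times M^\circ)$. By Lemma \ref{lem:dep}, there is therefore a trajectory $U^0$ starting from $u_0$ with $\|U^0(T)-u_1\|_{\mathbf H}\leq\varepsilon/2$.

Let $\eta\in C^\infty(M)$ be positive in $M^\circ$, zero on $\partial M$, and without critical points outside $\omega$. As in \cite[Lemma 1.1]{FI}, it is obtained by moving the critical points of a Morse function into $\omega$. Set $\Psi=t(T-t)\eta(x)$. There is $c_1>0$ such that $\cD(U^0)\subset\{\Psi\geq c_1\}$. The set
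\[
\Sigma=\{\Psi\geq c_1\}\setminus((0,T)\times\omega)
\]
is a compact subset of $(0,T)\times M^\circ$.

Let $(t_0,x_*)\in\Sigma$. For small $r$, take normal coordinates centered at the point $\exp_{x_*}(r\nabla\eta/(2|\nabla\eta|))$, in which $x_*=(r/2,0,\dots,0)$. On the corresponding cylinder $\cC$,
\[
\Psi=\Psi(t_0,x_*)-t_0(T-t_0)|\nabla\eta(x_*)|\,(x^1-r/2)+O(r^2).
\]
Thus $\min_{\cC^-}\Psi>\Psi(t_0,x_*)$ for $r$ small. The point $(t_0,x_*)$ is interior to $\cK_0$. It therefore has an open neighborhood $O\subset\cK_0$ with $\sup_O\Psi<\min_{\cC^-}\Psi$.

Cover $\Sigma$ by finitely many such sets $O_1,\dots,O_N$, ordered so that $\sup_{O_i}\Psi$ is nondecreasing in $i$. Then $\cC_i^-$ is contained in $\{\Psi\geq c_1\}$ and is disjoint from $O_1,\dots,O_i$. We apply Proposition \ref{prop:local} to the cylinders in this order, each time with error $\varepsilon/(2N)$. After the $i$-th step, the force is supported in $\{\Psi\geq c_1\}\setminus(O_1\cup\dots\cup O_i)$. After the last step, it is supported in $(0,T)\times\omega$.
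\end{proof}

\subsection{Part 2: removing the force from a cylinder}

\begin{defn}
Let $R:\cC\to G$ be smooth. A trajectory $U$ is \emph{$(R,c,\delta)$-flat} if $U=\Pi(R\,E(v))$ near $\cK_c$, for a smooth map $v=(a,w)$ with $|w|\leq\delta$ on $\cK_c$.
\end{defn}

\begin{lem}[Insertion of a wave]\label{lem:layer}
There is $\delta\in(0,\delta_0)$, depending only on $M$, $\cN$ and $\cC$, with the following property. Let $c\in[0,r/2)$ and $\varepsilon>0$, and let $U$ be $(R,c,\delta)$-flat.

\noindent(i) There are $c'\in(c,r/2)$ and an $(R,c',\delta/2)$-flat $\varepsilon$-modification $U'$ of $U$ such that
\[
\cD(U')\subset(\cD(U)\setminus\cK_c)\cup\cC^-\cup\cK_{c'}.
\]

\noindent(ii) If $R$ is constant, there is an $\varepsilon$-modification $U'$ of $U$ such that
\[
\cD(U')\subset(\cD(U)\setminus\cK_c)\cup\cC^-.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Since $\cC$ is contractible, there is a smooth map $R:\cC\to G$ with $U=\Pi(R\,o)$ on $\cC$. Thus $U$ is $(R,0,\delta)$-flat, with $v=0$. Set
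\[
R_i(t,x)=R\big((1-i/N)(t,x)\big),\qquad0\leq i\leq N.
\]
Then $R_0=R$ and $R_N$ is constant. By Lemma \ref{lem:flat}(ii), we can fix $N$ so large that every $(R_i,c,\delta/2)$-flat trajectory is $(R_{i+1},c,\delta)$-flat.

We apply Lemma \ref{lem:layer}(i) $N$ times, with error $\varepsilon/(N+1)$. This gives numbers $0=c_0<\dots<c_N<r/2$ and $(R_i,c_i,\delta)$-flat trajectories $U^i$ such that
\[
\cD(U^i)\subset(\cD(U)\setminus\cK_0)\cup\cC^-\cup\cK_{c_i}.
\]
Lemma \ref{lem:layer}(ii), applied to $U^N$, removes $\cK_{c_N}$.
\end{proof}

\subsection{Part 3: gluing the wave to a trajectory}

\begin{proof}[Proof of Lemma \ref{lem:layer}]
We treat both cases together. We shall choose successively a constant $C_*\geq1$, then $\delta$ with $3C_*\delta\leq\delta_0$, and finally $\mu$. Let $y_*>0$ be defined by $C_*e^{-\Lambda y_*}=1/4$.

The constants in $O(\cdot)$ depend only on $M$, $\cN$ and $\cC$. Those in $O_U(\cdot)$ may also depend on $U$, $R$, $v$, $c$, $C_*$ and $\delta$, but not on $\mu$.

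\emph{Step 1. The equation in coordinates.} Let $f$ be the force of $U$, and extend $\chi(y)$ by $1$ outside $\cC$. Away from the sets where a new force is allowed, we want to solve, in the original variables,
\begin{equation}\label{eq:goal}
\partial_tu-\tau(u)=\chi(y)f^{u^\perp}.
\end{equation}
The right-hand side is supported in $\cD(U)\setminus\cK_c$. For each $(t,x)$, the map $v\mapsto\Pi(R(t,x)E(v))$ is a local isometry for the metric of Lemma \ref{lem:flat}. Hence, for $u=\Pi(R\,E(v))$, equation \eqref{eq:goal} reads $\cP(v)=0$ in the rescaled variables, where
\begin{gather*}
\cP(v)=\partial_tv-\Delta v-\mathcal G(v),\\
\mathcal G(v)=\Gamma(w)(\nabla v,\nabla v)+\mu^{-1}N_1\nabla v+\mu^{-2}N_0+\mu^{-2}\chi(y)N_2.
\end{gather*}
The $N_i$ are smooth functions of $v$ and of the original variables, and do not depend on $\mu$. In case (ii), $N_0=N_1=0$.

\emph{Step 2. The unknowns.} Let $\mathfrak B$ be the set of pairs $(\hat v,h)$ of $\fa\times\fa^\perp$-valued functions, with $\hat v=(\hat a,\hat w)$, such that
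\begin{gather*}
\supp\hat v\subset\overline{\Omega_1},\qquad\|\hat a\|_{7/2,\sigma_1}+\|\hat w\|_{7/2,\sigma_2}\leq C_*\delta,\\
\supp h\subset\overline{\Omega_2}\cap\{y\leq-\ell\},\qquad\|h\|_{3/2,1}\leq\mu^{-8}.
\end{gather*}
This set is convex, and it is compact for uniform convergence. The function $\hat v$ will correct the wave. The auxiliary force $h$ will cancel the error made in cutting off their tails.

We apply Lemma \ref{lem:dep}, starting from a positive time before $\cC$, with the coefficients $\mu^2h$. As fields $e_i$ we take the coordinate fields of $\Pi(R\,E(\cdot))$ near the graph of $U$ over $\cK_c$, extended by a cutoff. In the original variables $\mu^2h$ is $O(\mu^{-4})$ in $C^{3/2}$. So we obtain a solution, denoted by $U_h$, which is $O_U(\mu^{-4})$-close to $U$ in $C^{7/2}$ and equal to $U$ at earlier times.

Near $\cK_c$ we write $U_h=\Pi(R\,E(v^h))$, with $v^h=(a^h,w^h)$ close to the given coordinates of $U$. Then $\cP(v^h)=h$ for $y\leq-2$. On the unit cubes $Q$ meeting $\{y\geq-4\ell\}$ we have, for $\mu$ large,
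\begin{equation}\label{eq:outer}
\|w^h\|_{C^{7/2}(Q)}\leq2\delta,\qquad\|\nabla v^h\|_{C^{5/2}(Q)}+\|\partial_tv^h\|_{C^{3/2}(Q)}=O_U(\mu^{-1}).
\end{equation}

Let $\zeta=\zeta_1\zeta_2\zeta_3$ be a product of cutoffs with bounded derivatives, chosen as follows.
\begin{itemize}
\item $\zeta_1(x^1)$ equals $1$ for $x^1\geq r/5$ and is supported in $\{x^1>r/6\}$.
\item $\zeta_2(y)$ equals $1$ for $y\geq-2\ell$ and is supported in $\{y>-3\ell\}$.
\item $\zeta_3=\chi(y-y_*-3)$ in case (i), and $\zeta_3=1$ in case (ii).
\end{itemize}
Define
\[
v_*=(a^h,\chi(y)w^h),\qquad\tilde v=v_*+(\theta H,0)+\hat v,\qquad v^\sharp=v_*+\zeta(\tilde v-v_*).
\]
The map $v^\sharp$ is our candidate. It is defined on the whole of $\{y>-4\ell\}$, and it equals $v^h$ for $y\leq-3\ell$. The $w$-components of all three maps are bounded by $3C_*\delta\leq\delta_0$. Set
\[
Y_j=(1-\chi(y))\nabla\alpha_j(a^h+\hat a),\qquad\mathcal V(a,w)=\big(0,(|\alpha_j(H)X+Y_j|^2w_j)_j\big).
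\]
Let $\mathcal V_\zeta$ be the same operator with $\zeta Y_j$ in place of $Y_j$. Finally, set
\begin{align*}
F&=(F_a,F_w)=\zeta\big(h-\cP(v_*)+\mathcal G(\tilde v)-\mathcal G(v_*)-\mathcal V\hat v\big),\\
h'&=\zeta_1\,\chi(y/\ell)\big(h-\cP(v^\sharp)\big).
\end{align*}
We look for $(\hat v,h)\in\mathfrak B$ such that
\begin{equation}\label{eq:fixed}
(\partial_t-\Delta-\mathcal V_\zeta)\hat v=F\ \text{ in }\Omega_2,\qquad h=h'.
\end{equation}

\emph{Step 3. Estimate of the source.} We claim that, on $\mathfrak B$,
\begin{equation}\label{eq:source}
\|F_a\|_{3/2,\rho_1}+\|F_w\|_{3/2,\rho_2}=O(\delta+C_*^2\delta^2)+O_U(\ell^K/\mu).
\end{equation}
In this step, all bounds are in $C^{3/2}$ on unit cubes. This space is an algebra.

We begin with the terms of $\mathcal G(\tilde v)-\mathcal G(v_*)$ that contain the $N_i$. They contribute to $F$ only for $y\leq y_*+2$ in case (i), and only for $y\leq-1$ in case (ii). There $\tilde v$ is bounded and $\tilde v-v_*=O_U(\sigma_1)$, together with its gradient. These terms are therefore $O_U(\sigma_1/\mu)$, which is admissible in \eqref{eq:source}.

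Next, $h-\cP(v_*)$ vanishes for $y\leq-2$. By \eqref{eq:outer}, it is $O(\delta)+O_U(\mu^{-1})$ for $-2\leq y\leq0$. For $y\geq-1$ we have $v_*=(a^h,0)$, and this term is $O_U(\mu^{-1})$. That is admissible in case (i), where $y\leq y_*+2$ on $\supp\zeta$. It is also admissible in case (ii), since the $w$-component is then zero and $\rho_1$ is bounded below for $y\geq-1$.

It remains to bound
\[
\mathcal E=\Gamma(\tilde w)(\nabla\tilde v,\nabla\tilde v)-\Gamma(w_*)(\nabla v_*,\nabla v_*)-\mathcal V\hat v.
\]
For $y\geq-1$ we have $w_*=0$, $\tilde w=\hat w$ and $\alpha_j(H)X+Y_j=\nabla\alpha_j(\tilde a)$. Since $\nabla\tilde v=O(e^y)$, formula \eqref{eq:Gamma} gives
\[
\mathcal E=\mathcal R(\hat w)(\nabla\tilde v,\nabla\tilde v)=O\big(C_*^2\delta^2e^{(2-2\Lambda)y}\big).
\]
For $y\leq0$ we expand $\nabla\tilde v=(XH,0)+\nabla v_*+\nabla\hat v$ and use
\begin{gather*}
X=O(\sigma_1),\qquad\hat w,\ \nabla\hat v,\ \Gamma(\tilde w)-\Gamma(w_*)=O(C_*\delta\sigma_1),\\
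\Gamma(\tilde w)=O(C_*\delta),\qquad\nabla v_*,\ Y_j=O(C_*\delta\sigma_1)+O_U(\mu^{-1}).
\end{gather*}
By \eqref{eq:Gamma}, the terms $\alpha_j(H)^2|X|^2\hat w_j$ cancel. We are left with
\[
\mathcal E=\big(0,(\alpha_j(H)^2|X|^2\chi(y)w_j^h)_j\big)+O(C_*^2\delta^2\sigma_1^2)+O_U(\sigma_1/\mu).
\]
The first term is $O(\delta\sigma_1^2)$. For $-4\ell\leq y\leq0$ we have $\sigma_1^2\leq C\rho_1$ and $\sigma_1\leq C\ell^K\rho_1$. This proves \eqref{eq:source}.

\emph{Step 4. The fixed point.} Since $\Phi'\leq1/4$, we have
\[
\|\zeta Y_j\|_{5/2,e^{y/2}}=O(C_*\delta)+O_U(\mu^{-1}).
\]
If this is at most $\delta_1$, Proposition \ref{prop:linear} applies to each component. With \eqref{eq:source}, it gives for $\mu$ large a function $\hat v'=(\hat a',\hat w')$, supported in $\Omega_1$, such that
\begin{equation}\label{eq:frozen}
(\partial_t-\Delta-\mathcal V_\zeta)\hat v'=F\quad\text{in }\Omega_2
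\end{equation}
and
\[
\|\hat a'\|_{7/2,\sigma_1}+\|\hat w'\|_{7/2,\sigma_2}\leq C_1(2\delta+C_*^2\delta^2).
\]
The constant $C_1\geq1$ depends only on $M$, $\cN$ and $\cC$. We take $C_*=3C_1$. We then fix $\delta$ so small that $C_*^2\delta\leq1$, that $3C_*\delta\leq\delta_0$, and that the term $O(C_*\delta)$ above is at most $\delta_1/2$. These choices do not depend on $U$, $R$ or $c$.

For $y\leq-2$ we have $h-\cP(v^\sharp)=\cP(v_*)-\cP(v^\sharp)$. Hence $h'$ is supported in $\supp\zeta\cap\{y\leq-\ell\}$, and
\[
\|h'\|_{3/2,1}=O_U(e^{-b_-\ell}),
\]
which is at most $\mu^{-8}$ for $\mu$ large. Therefore $(\hat v',h')\in\mathfrak B$.

To each $(\hat v,h)\in\mathfrak B$ we associate the set of all $(\hat v',h')\in\mathfrak B$ for which $\hat v'$ solves \eqref{eq:frozen} and $h'$ is given by Step 2. This set is nonempty and convex. By interpolation and Lemma \ref{lem:dep}, uniform convergence in $\mathfrak B$ implies uniform convergence of $\hat v$ and $v^h$, together with their derivatives $\partial_t$, $\nabla$ and $\nabla^2$. So the correspondence has a closed graph.

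By the Kakutani--Fan--Glicksberg theorem \cite{Glicksberg}, a closed correspondence with nonempty convex values, on a compact convex subset of a locally convex space, has a fixed point. This gives a solution of \eqref{eq:fixed}.

\emph{Step 5. Conclusion.} Let $u=\Pi(R\,E(v^\sharp))$ on $\{y>-4\ell\}$, and $u=U_h$ elsewhere. Let $\mathcal Z$ be the compact set $\{y\geq-3\ell,\ x^1\leq r/5\}$, to which we add $\{y\geq y_*+1\}$ in case (i). We check that $u$ solves \eqref{eq:goal} outside $\mathcal Z$.
\begin{itemize}
\item Outside $\{y\geq-3\ell\}$, we have $u=U_h$ and $h=0$.
\item For $-3\ell\leq y\leq-2\ell$, the identity $h=h'$ reads $h=h-\cP(v^\sharp)$. Thus $\cP(v^\sharp)=0$.
\item For $y>-2\ell$ we have $\zeta=1$. Since $\theta$ solves the heat equation, the first identity in \eqref{eq:fixed} gives $\cP(v^\sharp)=h$. Then $h'=0$, and hence $\cP(v^\sharp)=h=0$.
\end{itemize}

By parabolic regularity, $u$ is smooth outside $\mathcal Z$ for positive times. We mollify $v^\sharp$ in a small neighborhood of $\mathcal Z$. This neighborhood is taken inside $\cC^-$ in case (ii), and inside $\cC^-\cup\{y>y_*\}$ in case (i). The result is a trajectory $U'$ with $U'(0)=U(0)$ and $U'(T)=U_h(T)$. It is an $\varepsilon$-modification of $U$ for $\mu$ large.

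The inclusions for $\cD(U')$ hold with $c'=c+y_*/\mu$, which is less than $r/2$ for $\mu$ large. In case (i), the $w$-component of $v^\sharp$ on $\cK_{c'}=\{y\geq y_*\}$ is $\zeta\hat w$. It is bounded by $C_*\delta e^{-\Lambda y_*}=\delta/4$. Hence $U'$ is $(R,c',\delta/2)$-flat if the mollification is fine enough.
\end{proof}

\section{Small-time global exact controllability}\label{sec:exact}

\subsection{Local exact controllability to trajectories}
Fix nonempty open sets $\omega''\Subset\omega'\Subset\omega$. We use the following observability inequality. Let $I=[s,s+\tau]$ with $\tau\leq1$. Suppose that $\phi:I\times M\to\R^m$ satisfies homogeneous Dirichlet or Neumann conditions, and that
\begin{equation}\label{eq:adjoint}
|\partial_t\phi+\Delta\phi|\leq C_2(|\phi|+|\nabla\phi|).
\end{equation}
Then, with $C=C(M,\omega'',C_2)$,
\begin{equation}\label{eq:obs}
\|\phi(s)\|_{L^2(M)}\leq e^{C/\tau}\|\phi\|_{L^2(I\times\omega'')}.
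\end{equation}
This is the standard consequence of the Carleman estimate of Fursikov and Imanuvilov \cite[Chapter I]{FI}, applied to each component. See \cite{FG,FGGP} for the dependence on $\tau$. That estimate is proved for variable coefficients, and it passes to $M$ by a partition of unity, whose commutators are of lower order.

\begin{prop}\label{prop:loc}
Let $\bar u$ be a smooth free solution on $[t_1,t_2]\times M$ satisfying \eqref{eq:bc}. There is $\varepsilon>0$ with the following property. For every $u_1\in\mathbf H$ with $\|u_1-\bar u(t_1)\|_{\mathbf H}\leq\varepsilon$, there is an $\cN$-valued map $u\in\mathcal X_{[t_1,t_2]}$ that satisfies \eqref{eq:bc} and
\[
\partial_tu=\tau(u)\ \text{ for }x\notin\omega',\qquad u(t_1)=u_1,\qquad u(t_2)=\bar u(t_2).
\]
\end{prop}

\begin{proof}
We use a time iteration with quadratic convergence, as in \cite{ACU}. Write $u=\exp_{\bar u}z$. As in \eqref{eq:z}, it suffices to solve
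\begin{equation}\label{eq:zloc}
\cL z=\mathcal Q(t,x,z,\nabla z)+h,\qquad z(t_2)=0,
\end{equation}
with $z(t_1)$ given and a section $h\in L^q$ supported in $\omega'$. The constant $C$ below may change from line to line.

Consider first the linear equation on $I=[s,s+\tau]\subset[t_1,t_2]$, with datum $z_0$. A solution of the adjoint equation is a section of $\bar u^*T\cN$. As an $\R^m$-valued function, it satisfies \eqref{eq:adjoint}. It also satisfies the homogeneous boundary condition; in the Neumann case this uses $\partial_{\mathbf n}\bar u=0$. By \eqref{eq:obs} and duality, there is a solution $z_1$ going from $z_0$ to $0$, with a control supported in $\omega''$ and of $L^2$ norm at most $e^{C/\tau}\|z_0\|_{L^2}$.

We now improve the regularity of this control. Let $z_2$ be the uncontrolled solution with datum $z_0$, and let $\vartheta(t)=(s+\tau-t)/\tau$. Let $\zeta_0\in C_c^\infty(\omega')$ be equal to $1$ near $\overline{\omega''}$. Set
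\[
z_{\rm lin}=\vartheta z_2+(1-\zeta_0)(z_1-\vartheta z_2).
\]
This section goes from $z_0$ to $0$, and
\[
h:=\cL z_{\rm lin}=\zeta_0\vartheta'z_2-[\cL,\zeta_0](z_1-\vartheta z_2)
\]
is supported in $\omega'$. The difference $z_1-\vartheta z_2$ has zero initial value, and its source is $-\vartheta'z_2$ outside $\omega''$. Local parabolic regularity therefore gives
\[
\|z_{\rm lin}\|_{\mathcal X_I}+\|h\|_{L^q}\leq e^{C/\tau}\|z_0\|_{\mathbf H}.
\]

We use the same control $h$ in the nonlinear equation. Since $q>n+2$, the space $\mathcal X_I$ controls $z$ and $\nabla z$ uniformly, with a constant that is polynomial in $1/\tau$. The term $\mathcal Q$ is quadratic. If $\|z_0\|_{\mathbf H}\leq e^{-C/\tau}$, the contraction principle applied to $z-z_{\rm lin}$ gives a solution with
\[
\|z\|_{\mathcal X_I}\leq e^{C/\tau}\|z_0\|_{\mathbf H},\qquad\|z(s+\tau)\|_{\mathbf H}\leq e^{C/\tau}\|z_0\|_{\mathbf H}^2.
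\]

We may assume that $t_2-t_1\leq1$. Divide $[t_1,t_2)$ into consecutive intervals $I_k$, $k\geq1$, of lengths proportional to $k^{-2}$, and iterate the construction. Let $\varepsilon_k$ be the norm of $z$ at the beginning of $I_k$. Then $\varepsilon_{k+1}\leq e^{Ck^2}\varepsilon_k^2$, so that
\[
2^{-k}\log\varepsilon_k\leq\tfrac12\log\varepsilon_1+C\sum_{j\geq1}j^22^{-j-1}.
\]
Given any $N$, we thus have $\varepsilon_k\leq e^{-N2^k}$ when $\varepsilon_1$ is small enough. For $N$ large, the smallness condition holds at each step, and the norms of $z$ and $h$ on the intervals $I_k$ are summable. This gives a solution of \eqref{eq:zloc} in $\mathcal X_{[t_1,t_2]}$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
The controlled solution is a homotopy, so (b) implies (a).

Assume (a), and fix $\max(T',0)<t_1<t_2<T$. On $[0,t_1]$, Theorem \ref{thm:approx} steers $u_0$ into the neighborhood of $\bar u(t_1)$ given by Proposition \ref{prop:loc}. We apply that proposition on $[t_1,t_2]$, and follow $\bar u$ on $[t_2,T]$.

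The resulting map belongs to $\mathcal X_{[0,T]}$. It solves the free equation outside a compact subset of $(0,T)\times\omega$, so it is smooth outside that set for $t>0$. We mollify it in a relatively compact neighborhood of that set in $(0,T)\times\omega$, and project back onto $\cN$. This gives a trajectory $u$ for which $f=\partial_tu-\tau(u)$ belongs to $C_c^\infty((0,T)\times\omega)$. Since $f$ is tangent to $\cN$ along $u$, the map $u$ is the solution of \eqref{eq:control}--\eqref{eq:bc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:blowup}]
Let $u_1$ be the value, at a small positive time, of the free solution starting from $u_0$. It is the final value of a smooth free solution, and it is homotopic to $u_0$. By Theorem \ref{thm:exact}, we can steer $u_0$ to $u_1$ in time $1$, and also $u_1$ to itself in time $1$. We use the first control once and repeat the second one indefinitely. The controls vanish near the integer times, so both the control and the solution are smooth across them.
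\end{proof}

\end{document}
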